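\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Classification of compact ancient Gauss curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the compact convex ancient solutions to the $\alpha$-Gauss curvature flow in $\R^{n+1}$, for all $n\ge1$ and $\alpha>\frac12$. Apart from the shrinking sphere, each solution sweeps out a cylinder $\Omega\times\R^k$ over a bounded convex domain, and each such cylinder is swept out by exactly one solution up to translations. The exponent $\frac12$ is optimal. For general $\alpha>0$, the cylinder $\Omega\times\R^k$ carries a compact ancient solution if and only if $\alpha>\frac1{k+1}$.
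\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family of convex hypersurfaces $\Sigma_t\subset\R^{n+1}$ solves the \textit{$\alpha$-Gauss curvature flow} ($\alpha$-GCF) if
\begin{equation}
X_t=-K^\alpha\nu,
\end{equation}
where $K$ is the Gauss curvature, $\nu$ is the outer unit normal, and $\alpha>0$. The case $\alpha=1$ goes back to Firey \cite{Firey}. For $\alpha>\frac1{n+2}$, every smooth closed strictly convex solution contracts to a round point, by work of many authors including \cite{An98,An99,An03,GN,AGN,BCD}. We study the compact solutions that are \textit{ancient}, that is, defined for all sufficiently negative times. Such a solution \textit{sweeps out} the union of the open regions that it encloses.

\bigskip

For $n=\alpha=1$, Daskalopoulos-Hamilton-Sesum \cite{DHS} proved that the only compact convex ancient solutions are the circles and the paperclips; see also \cite{Wang,BLT20}. For $n=1$ and $\alpha>\frac12$, S.~Chen \cite{Chen} extended the dichotomy of X.-J.~Wang \cite{Wang}: a solution is a circle or lies in a strip. Bourni-Clutterbuck-Nguyen-Stancu-Wei-Wheeler \cite{BCNSWW} constructed a solution in a strip for $\alpha\in(\frac12,1)$ and proved its uniqueness for $\alpha\in(\frac23,1)$. In higher dimensions, the dichotomy between entire solutions and solutions in a slab holds for the mean curvature flow \cite{Wang}, and Sheng-Zhu \cite{SZ} recently proved it for a class of elliptic speeds of degree one.

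\bigskip

The Gauss curvature flow has many more ancient solutions when $n\ge2$. For $\alpha>\frac12$, Urbas \cite{Urbas} found a translator in each cylinder $\Omega\times\R$ with bounded convex cross-section. For $\alpha=1$ and $\partial\Omega\in C^{1,1}$, B.~Choi-K.~Choi-Daskalopoulos \cite{CCD} proved that exactly one compact ancient solution is asymptotic to $\Omega\times\R$. Their regularity assumption and the restriction $\alpha>\frac23$ in \cite{BCNSWW} have the same origin: the proofs need the volume under the translator to be finite.

More recently, B.~Choi-K.~Choi-Noh \cite{CCN} constructed two kinds of rotationally symmetric examples in $\R^3$. One is a \textit{pancake} in a slab for $\alpha=1$, which has flat sides, unlike its mean curvature counterpart \cite{BLT21}. The other is a \textit{sausage} in a round cylinder for each $\alpha>\frac12$.

\subsection{Main theorems}

All solutions in this paper are compact convex viscosity solutions in the sense of Definition \ref{def:visc}. We determine the ancient ones for $\alpha>\frac12$, with no assumption on symmetry, regularity or asymptotics.

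\begin{theorem}[classification]\label{thm:main}
Let $n\ge1$ and $\alpha>\frac12$. An ancient solution to the $\alpha$-GCF in $\R^{n+1}$ either is a shrinking sphere or, after a rotation, sweeps out $\Omega\times\R^k$, where $1\le k\le n$ and $\Omega\subset\R^{n+1-k}$ is a bounded open convex set. Conversely, every such cylinder is swept out by an ancient solution, which is unique up to translations in time and along $\R^k$.
\end{theorem}

The next theorem describes these solutions and covers all powers. The \textit{eccentricity} of a convex body is the ratio of its diameter to its inradius. For $\alpha>\frac1{k+1}$ we put
\begin{equation}\label{eq:R}
\beta=\frac1{1+(k-1)\alpha},\quad
\Theta=\int_{\R^{n+1-k}}(1+|\xi|^2)^{\frac1{2\alpha}-\frac{n+2}2}d\xi,\quad
R(s)=\Big[\Big(\frac{\Theta}{|\Omega|}\Big)^{\alpha}\frac s\beta\Big]^\beta .
\end{equation}

\begin{theorem}[ancient flows in a cylinder]\label{thm:cyl}
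Let $\alpha>0$ and $1\le k\le n$, and let $\Omega\subset\R^{n+1-k}$ be a bounded open convex set containing $0$.
\begin{enumerate}
\item If $\alpha\le\frac1{k+1}$, then $\overline\Omega\times\R^k$ contains no ancient solution.
\item If $\alpha>\frac1{k+1}$, then up to translations exactly one ancient solution sweeps out $\Omega\times\R^k$ and has projections to $\R^k$ of bounded eccentricity as $t\to-\infty$. After a translation it is $O(k)$-symmetric. The body that it encloses lies between $(1\pm o(1))\big(\overline\Omega\times\overline B{}^k_{R(|t|)}\big)$ as $t\to-\infty$.
\item If $\alpha>\frac1k$, $B\subset\Omega$ is an open ball and $0<\theta<1$, then this solution encloses $\overline B\times\overline B{}^k_{\theta R(|t|)}$ for all sufficiently negative $t$. If $\Omega$ is itself a ball, the solution in {\rm(2)} touches $\partial\Omega\times\R^k$ if and only if $\alpha>\frac1k$.
\end{enumerate}
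\end{theorem}

Thus a slab in $\R^{n+1}$ contains a pancake exactly when $\alpha>\frac1{n+1}$, and the pancake has flat sides on the two hyperplanes exactly when $\alpha>\frac1n$. The examples of \cite{CCN} are the cases $(n,k,\alpha)=(2,2,1)$, and $(n,k)=(2,1)$ with $\Omega$ a disk. By Theorem \ref{thm:main} they are unique, even among non-symmetric solutions. The same theorem removes the regularity assumption in \cite{CCD}, and settles the range $\alpha\in(\frac12,\frac23]$ left open in \cite{BCNSWW}.

The exponent in Theorem \ref{thm:main} cannot be lowered in any dimension.

\begin{theorem}[entire ovals]\label{thm:oval}
For $n\ge1$ and $\frac1{n+2}<\alpha\le\frac12$, there is an ancient solution which sweeps out $\R^{n+1}$ and is not a shrinking sphere.
\end{theorem}

We do not classify all solutions for $\alpha\le\frac12$, and we do not consider non-compact ones.

\subsection{Outline of the paper}

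We normalize the flow by linear maps. This produces anisotropic flows whose weights concentrate on a great subsphere; Section \ref{sec:pre} sets this up. In Section \ref{sec:lim} we show that the resulting limits are products of a static body and a shrinking ball. The main step combines Alexandrov reflection with the parabolic Alexandrov-Bakelman-Pucci argument of Krylov and Tso \cite{Tso}. It was suggested by the use of reflection in \cite{GN} to locate the entropy point. In Section \ref{sec:sweep} we find the swept region by summing width increments over dyadic times, as in \cite{Wang,Chen}. Section \ref{sec:ex} contains the existence and non-existence results.

In Section \ref{sec:uni} we prove uniqueness. We use Wulff shapes to show that the normalized difference of two solutions converges to a solution of a heat equation on $\Sp^{k-1}$. This requires neither curvature estimates nor information on translators. Section \ref{sec:flat} treats flat sides by a barrier, in the spirit of \cite{Ham,CCN}.

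\section{Preliminaries}\label{sec:pre}

We write $N=n+1$ and $p=1/\alpha$. We use the \textit{backward time} $s=-t$, so the enclosed bodies $\K_s$ increase with $s$. A convex body is compact with non-empty interior, and it is called smooth if its boundary is smooth with positive curvature. The notation $a\asymp b$ means $cb\le a\le Cb$ with positive constants.

Given $1\le k\le N$, we put $m=N-k$, and write points as $(x,y)$ and normal vectors as $\eta=(\xi,\zeta)$ in $\R^m\times\R^k$. We identify $\R^k$ with $\{0\}\times\R^k$ and let $\pi$ be the orthogonal projection onto it. The surface measure of $\Sp^{k-1}\subset\Sp^n$ is $\sigma$, which is the counting measure if $k=1$. The number
\[
\kappa:=2k\beta-p=\beta(k+1-p)
\]
is positive exactly when $\alpha>\frac1{k+1}$.

\begin{definition}[viscosity solution, cf. \cite{An00,CCN}]\label{def:visc}
A family of convex bodies is a \textit{viscosity solution}, or simply a \textit{flow}, if any smooth solution which lies inside it (respectively, encloses it) at some time $t$ continues to do so at later times.
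\end{definition}

\begin{proposition}[{\cite[Theorem 15]{An00}, cf. \cite[Section 2]{CCN}}]\label{prop:wp}
Every convex body is the initial value of a unique flow. The flow is continuous in time, shrinks to a point in finite time, and is smooth if the body is smooth. Flows preserve inclusions and depend continuously on the initial body in the Hausdorff distance.
\end{proposition}

In particular, on compact time intervals a flow is a uniform limit of smooth flows. Unless stated otherwise, flows become extinct at $s=0$.

We denote by $h_L$ and $\A_L$ the support function and the surface area measure of a convex body $L$, and refer to \cite{Sch} for their standard properties. The measure $\A_L$ is weakly continuous in $L$, and Minkowski's inequality states that
\begin{equation}\label{eq:mink}
\int_{\Sp^n}(h_{L'}-h_L)\,d\A_L\ge N|L|^{1-\frac1N}\big(|L'|^{\frac1N}-|L|^{\frac1N}\big).
\end{equation}
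For a flow we write $S(\cdot,s)=h_{\K_s}$ and $\A_s=\A_{\K_s}$. Support functions are extended to $\R^N$ with homogeneity one. Let $W[u]=\bar\nabla^2u+u\bar g$ on $(\Sp^n,\bar g)$. A smooth flow satisfies
\begin{equation}\label{eq:flow}
F^p\det W[S]=\rho,\qquad F:=\partial_sS,
\end{equation}
with $\rho=1$. For $A\in GL(N)$ and $T>0$, the \textit{rescaled flow} $A^{-1}\K_{Ts}$ has support function $S(A^{-\top}\eta,Ts)$. By the transformation law of the Gauss curvature, it satisfies \eqref{eq:flow} with
\begin{equation}\label{eq:rho}
\rho(\eta)=T^p(\det A)^{-2}|A^{-\top}\eta|^{p-N-1}.
\end{equation}
We call $\mu=\rho\,d\eta$ its \textit{weight}. Equivalently, $\mu$ is the image of $T^p|\det A|^{-1}|A^\top\nu|^{1-p}d\nu$ under $\nu\mapsto A^\top\nu/|A^\top\nu|$. If $\kappa>0$ and $A=\diag(I_m,lI_k)$ with $l\asymp T^\beta$, then
\begin{equation}\label{eq:rhosmall}
\rho\le CT^{-\kappa}|\xi|^{p-N-1}.
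\end{equation}

The linearization of \eqref{eq:flow} at a smooth solution is
\[
\LL u=-\partial_su-\alpha F\tr\big(W[S]^{-1}W[u]\big).
\]
It obeys the maximum principle in the direction of decreasing $s$. We have
\begin{equation}\label{eq:L}
\LL F=0,\qquad \LL S=-(1+n\alpha)F,\qquad
-\LL h\ge\partial_sh+n\alpha F\Big(\frac{F^p\det W[h]}{\rho}\Big)^{\frac1n}\ \text{ if }W[h]\ge0,
\end{equation}
the last by the arithmetic-geometric mean inequality. If $S'$ is a second solution with the same $\rho$, and $q=F'/F$, then $-\LL S'\ge F(q+n\alpha q^{-1/(n\alpha)})\ge(1+n\alpha)F$. Hence
\begin{equation}\label{eq:sub}
\LL(S'-S)\le0 .
\end{equation}

\begin{definition}[limit flow]
A \textit{limit flow} with weight $\mu$ is a family of convex bodies $\K_s$, $s>0$, which is the Hausdorff limit of rescaled ancient flows $A_j^{-1}\K^j_{T_js}$ whose weights $\mu_j=\rho_jd\eta$ converge weakly to $\mu$.
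\end{definition}

A limit flow is also a limit of smooth solutions $S_j$ to \eqref{eq:flow} on $[1/j,j]$, with the same $\rho_j$. We call these its \textit{smooth approximations}. For $s<s'$ we write
\[
F_{s,s'}=\frac{S(\cdot,s')-S(\cdot,s)}{s'-s}.
\]

\begin{lemma}[weak equation]\label{lem:weak}
For a limit flow, $S$ is concave in $s$, and for $s''<s<s'$ we have
\begin{equation}\label{eq:weak}
F_{s,s'}^p\,\A_s\le\mu\le F_{s'',s}^p\,\A_s .
\end{equation}
Its smooth approximations satisfy, locally uniformly,
\begin{equation}\label{eq:speed}
F_{s,s'}-o(1)\le F_j(\cdot,s)\le F_{s'',s}+o(1).
\end{equation}
For a rescaled flow defined only on $(0,T]$, the inequalities \eqref{eq:weak} hold up to a factor $C(n,\alpha)$, the first for $s'\le T$ and the second for $s\le T/2$. Also $F_{s,s'}\le2F_{s'',s}$ for $s'\le T/2$.
\end{lemma}

\begin{proof}
For a smooth flow starting at $s=T$, the Harnack inequality \cite{Chow,An94} says that $(T-s)^{\frac{n\alpha}{1+n\alpha}}F(\eta,s)$ is non-increasing in $s$. This property survives rescaling. Integrating it gives $F_{s,s'}\le(1+n\alpha)F(\cdot,s)$. It also gives $F(\cdot,s)\le2F(\cdot,s'')$ for $s\le T/2$, where the factor $2$ can be replaced by $1+o(1)$ as $T\to\infty$. All assertions follow from these bounds, the identity $F^p\A_s=\mu$, and the weak continuity of area measures.
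\end{proof}

\begin{lemma}[lifetime]\label{lem:life}
Let $w(\eta,s)=S(\eta,s)+S(-\eta,s)$. Every rescaled flow and every limit flow satisfies
\[
s^p\int_{\Sp^n}w(\cdot,s)^{1-p}\,d\mu\asymp|\K_s|,
\]
with constants depending only on $n$ and $\alpha$.
\end{lemma}

\begin{proof}
The statement passes to limits, and it is invariant under rescaling by \eqref{eq:rho}. By John's theorem we may thus consider a rescaled flow with $s=1$ and $B_1\subset\K_1\subset \overline B_N$, and we must show $\mu(\Sp^n)\asymp1$. The upper bound follows from $\mu\le CF_{1/4,1/2}^p\A_{1/2}$. For the lower bound, choose $s_0$ with $|\K_{s_0}|=\frac12|\K_1|$. The function $u=S(\cdot,1)-S(\cdot,s_0)$ satisfies $0\le u\le 2N$, and $\int u\,d\A_{s_0}\ge c$ by \eqref{eq:mink}. Hence $c\le\int u^pd\A_{s_0}\le C\mu(\Sp^n)$.
\end{proof}

If an ancient flow shrinks to the origin, concavity gives
\begin{equation}\label{eq:doubling}
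\K_s\subset\K_{\lambda s}\subset\lambda\K_s\qquad(\lambda\ge1).
\end{equation}
Consider rescalings of such flows whose slices at $s=1$ have \textit{bounded geometry}, meaning that their diameters and inradii lie between two fixed positive constants. By \eqref{eq:doubling} and Lemma \ref{lem:life}, a subsequence converges to a limit flow with non-zero weight.

\begin{lemma}[slow chords]\label{lem:chord}
Suppose that a rescaled flow or a limit flow satisfies $B_r\subset\K_s\subset\K_{s'}\subset B_{1/r}$. If $X\in\partial\K_s$ and $(1+\theta)X\in\K_{s'}$ with $0<\theta\le1$, then
\[
\theta^{N+p}\le Cr^{-C}(s'-s)^p\,\mu(\{\eta:X\cdot\eta\ge r/2\}),\qquad C=C(n,\alpha).
\]
\end{lemma}

\begin{proof}
Let $X'=(1+\frac\theta2)X$ and $G=\{\eta:X'\cdot\eta\ge S(\eta,s)\}$. On $G$ we have $X\cdot\eta\ge r/2$ and $S(\eta,s')-S(\eta,s)\ge\theta r/4$. A supporting hyperplane at $X$ shows that $X'$ has distance at least $\theta r/2$ from $\K_s$. So $\operatorname{conv}(X',\K_s)\setminus\K_s$ contains the ball $X'+\frac18\theta r^2(B_r-X')$, and
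\[
c(\theta r^3)^N\le|\operatorname{conv}(X',\K_s)\setminus\K_s|=\frac1N\int_G(X'\cdot\eta-S)\,d\A_s\le\frac{\A_s(G)}r .
\]
Now apply the first inequality of \eqref{eq:weak} on $G$.
\end{proof}

\begin{lemma}[concentration of the weight]\label{lem:conc}
Let $\alpha>\frac1{k+1}$ and $A_j^\top A_j/\|A_j\|^2\to\pi$. Put $c_j=T_j^p\|A_j\|^{1-p}/|\det A_j|$. Then $\mu_j/c_j\to\Theta\sigma$ weakly, where $\Theta=1$ if $k=N$.
\end{lemma}

\begin{proof}
By polar decomposition we may assume that $A_j$ is symmetric and $A_j/\|A_j\|\to\pi$. For large $j$ we have $\frac12|\pi_j\nu|\le|A_j\nu|/\|A_j\|\le1$, where $\pi_j$ projects onto the top $k$ eigenvectors. Since $p-1<k$, the functions $(|A_j\nu|/\|A_j\|)^{1-p}$ are uniformly integrable on $\Sp^n$. So $\mu_j/c_j$ converges to the image of $|\pi\nu|^{1-p}d\nu$ under $\nu\mapsto\pi\nu/|\pi\nu|$, which is $\Theta\sigma$.
\end{proof}

\section{Collapsed limit flows}\label{sec:lim}

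In this section $1\le k\le N$ and $\alpha>\frac1{k+1}$.

\begin{definition}[$k$-limit]
A limit flow is a \textit{$k$-limit} if the flows $\K^j$ shrink to the origin, $A_j^\top A_j/\|A_j\|^2\to\pi$, and the projections $D_s=\pi\K_s$, $s>0$, have uniformly bounded eccentricity.
\end{definition}

By Lemma \ref{lem:conc}, the weight of a $k$-limit is $c\sigma$ with $c>0$. We write $d(s)=\diam D_s$ and $\U=\bigcup_s\inte\K_s$. The \textit{fibers} of a set are its intersections with the subspaces $\pi^{-1}(y)$.

\begin{lemma}[static fibers]\label{lem:fiber}
For a $k$-limit, the fibers of $\K_s$ and $\K_{s'}$ over $\inte D_s$ coincide whenever $s<s'$. Moreover,
\begin{equation}\label{eq:growth}
d(s')/d(s)\ge c\,(s'/s)^{\frac p{n+p}}.
\end{equation}
\end{lemma}

\begin{proof}
Move the origin to an interior point of $\K_s$ in the given fiber, and apply Lemma \ref{lem:chord} to $X\in\R^m\times\{0\}$. Since $X\cdot\eta=0$ on the support of the weight, the fiber does not grow.

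Next choose $z\in\K_s$ over the center of an inscribed ball of $D_s$. The body $z+c\frac{d(s)}{d(s')}(\K_{s'}-z)$ lies in $\K_{s'}$ and projects into $\inte D_s$, so it lies in $\K_s$. Hence $|\K_{s'}|\le C(d(s')/d(s))^N|\K_s|$. Lemma \ref{lem:life} gives $s^p\asymp|\K_s|d(s)^{p-1}$, and \eqref{eq:growth} follows.
\end{proof}

For each $T>0$ there is $A_T$ with $\pi A_T=d(T)\pi$ such that $A_T^{-1}\K_T$ has bounded geometry, uniformly in $T$. Indeed, write the John ellipsoid of $\K_T$ as a translate of $A\overline B_1$, where $A$ preserves $\R^m\times\{0\}$. Then $\pi A=A'\pi$, the singular values of $A'$ are comparable to $d(T)$, and we take $A_T=A\diag(I_m,d(T)A'^{-1})$.

The flows $A_T^{-1}\K_{Ts}$ are $k$-limits with projections $D_{Ts}/d(T)$. By a diagonal argument, their subsequential limits as $T\to\infty$ are again $k$-limits. We call them \textit{blow-downs}.

We first show that $D_s$ exhausts $\R^k$. The tool is the following estimate.

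\begin{lemma}[Alexandrov-Bakelman-Pucci estimate]\label{lem:abp}
Let $S$ be a smooth solution to \eqref{eq:flow} on $[1,2]$ with $r\le S\le1/r$ and $F\le1/r$. Let $\phi\ge0$ be continuous on $\Sp^n\times[1,2]$, and smooth with $\LL\phi\le0$ on $\{\phi>0\}$. There are $c,C>0$ depending only on $n,\alpha,r$ such that $\theta=c\max\phi(\cdot,1)$ satisfies
\[
\theta^N\le C\iint_{\{\phi\ge\theta\}}\phi^NF^{-n-p}\,d\mu\,ds .
\]
\end{lemma}

\begin{proof}
We may assume $\theta>0$. By \eqref{eq:L}, the function $M=r^{-1}(S+(1+n\alpha)(2-s)F)$ satisfies $\LL M=0$ and $1\le M\le C$. Put $\psi=\theta(3-s)M-(2-s)\phi$. Then $\psi(\cdot,2)\ge\theta$, and $\min\psi(\cdot,1)<-\theta$ if $c$ is small.

Given $X\in B_\theta$, take the largest $s$ for which $\psi-X\cdot\eta$ vanishes at some $\eta$. There $\phi>0$. Otherwise $\theta(3-s)M-X\cdot\eta$ would vanish at this point and be non-negative on $\Sp^n\times[s,2]$, although its image under $\LL$ is $\theta M>0$. So $\psi$ is smooth near $(\eta,s)$, and at this point
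\[
X=\psi\eta+\bar\nabla\psi,\qquad\partial_s\psi\ge0,\qquad W[\psi]\ge0,\qquad0\le-\LL\psi\le\phi-\theta .
\]
The Jacobian of $(\eta,s)\mapsto\psi\eta+\bar\nabla\psi$ at such a point is $\partial_s\psi\det W[\psi]\le C\phi^NF^{-n}\det W[S]$. The area formula and \eqref{eq:flow} finish the proof.
\end{proof}

\begin{proposition}\label{prop:entire}
Every $k$-limit satisfies $\pi\U=\R^k$.
\end{proposition}

\begin{proof}
\textit{Step 1: reduction to a cone.} Let $\mathfrak D$ be the compact set of subsequential limits of $D_s/d(s)$ as $s\to\infty$. Each member contains $0$ and lies in the recession cone of $\pi\U$. The solid angle of the closed cone generated by $D\in\mathfrak D$ is lower semicontinuous in $D$. Let $\mathcal T$ be such a cone with least solid angle. It suffices to show $\mathcal T=\R^k$.

Suppose not, and replace the flow by a blow-down for which $D_1$ generates $\mathcal T$. Every body in the closure of $\{D_s/d(s):s>0\}$ now belongs to $\mathfrak D$, and it lies in $\mathcal T$ by \eqref{eq:doubling}. By minimality, each of them generates $\mathcal T$. In particular $\mathcal T$ lies in the recession cone of $\pi\U$ for the new flow.

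The interior of $\mathcal T$ meets the dual cone $\{v:v\cdot y\ge0\text{ on }\mathcal T\}$. Otherwise a separating vector would lie in the dual cone and have non-positive product with itself. Let $v$ be a unit vector in the intersection. Then
\begin{equation}\label{eq:wall}
S(-v,s)=0\quad\text{for all }s.
\end{equation}
By compactness, $S(\zeta,s)\ge c\,d(s)$ on the closed hemisphere $H=\{\zeta\in\Sp^{k-1}:\zeta\cdot v\ge0\}$. So \eqref{eq:growth} provides $\Lambda>1$ with
\begin{equation}\label{eq:rimspeed}
F_{s,\Lambda s}\ge c\,d(s)/s\quad\text{on }H,\text{ for all }s>0.
\end{equation}
Take $X_i\in\U$ with $\pi X_i=\pi X_0+iv$. A limit of $X_i/|X_i|$ is a recession direction of $\U$, and it is not in $\ker\pi$ because the fibers are bounded. Thus $\U$ has a recession direction $\tilde v$ with $\pi\tilde v=v$, and
\begin{equation}\label{eq:escape}
S(\cdot,s)\to\infty\ \text{ as }s\to\infty,\quad\text{locally uniformly on }\{\tilde v\cdot\eta>0\}.
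\end{equation}

\textit{Step 2: reflection.} Let $S'$ be the support function of the image of $\K_s$ under the oblique reflection $X\mapsto X-2(X\cdot v-1)\tilde v$. Let $\phi=(S'-S)_+$ on $\{\tilde v\cdot\eta\ge0\}$, and $\phi=0$ elsewhere. For $\zeta\in H$ and $\tau=\zeta\cdot v$, we have by \eqref{eq:wall}
\begin{equation}\label{eq:phi}
\phi(\zeta,s)=\big(S(\zeta-2\tau v,s)-S(\zeta,s)+2\tau\big)_+\le2 .
\end{equation}
The reflection is the limit of the maps
\[
X\mapsto X-2\Big(\frac{A_jX\cdot A_j\tilde v}{|A_j\tilde v|^2}-1\Big)\tilde v ,
\]
which $A_j$ conjugates to Euclidean reflections. They therefore take the smooth approximations $S_j$ to solutions $S_j'$ with the same $\rho_j$, and $S_j'=S_j$ on $\tilde v^\perp$. By \eqref{eq:sub}, the corresponding functions $\phi_j\to\phi$ are admissible in Lemma \ref{lem:abp}.

Fix $T$, rescale by $A_T$ and $T$, and move the origin to the center of an inscribed ball at time $1$. By \eqref{eq:doubling} and \eqref{eq:speed}, Lemma \ref{lem:abp} applies for large $j$ with $r$ independent of $T$. The limit weight is a multiple of $\sigma$, bounded independently of $T$. On compact subsets of $\{\phi>0\}$, the speeds $F_j$ have a positive lower bound by \eqref{eq:speed} and \eqref{eq:escape}. So the part of the integral away from $H$ tends to zero. Near $H$, \eqref{eq:rimspeed} gives $F_j\ge c$ with $c$ independent of $T$. Letting $j\to\infty$ and scaling back, we obtain
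\begin{equation}\label{eq:mean}
\max_{H}\phi(\cdot,T)^N\le\frac CT\int_T^{2T}\!\!\int_{H}\phi^N\,d\sigma\,ds\qquad\text{for all }T>0.
\end{equation}

\textit{Step 3: conclusion.} We claim that $\sigma(\{\phi(\cdot,s)>0\})\to0$ as $s\to\infty$. Since $d(s)\to\infty$, by \eqref{eq:phi} it is enough to show that for each limit $D$ of $D_s/d(s)$ the set
\[
Z=\{\zeta\in H:\tau>0,\ h_D(\zeta)=h_D(\zeta-2\tau v)\}
\]
is $\sigma$-null. If $\zeta\in Z$, a point $y\in\partial D$ with normal $\zeta-2\tau v$ satisfies $h_D(\zeta)\ge y\cdot\zeta=h_D(\zeta)+2\tau\,y\cdot v$. So $y\cdot v=0$, and $y$ has the two distinct normals $\zeta$ and $-v$. This is impossible if $k=1$.

If $k\ge2$, let $Z'$ be the set of $\zeta\in Z$ which are normal at only one point, so $\sigma(Z\setminus Z')=0$. Singular boundary points have zero area, so $\A_D(Z')=0$. On the other hand, $D$ is the projection of a slice $L$ of a blow-down. By \eqref{eq:weak} and the boundedness of the fibers of $L$, we have $\sigma\le C\A_L|_{\Sp^{k-1}}\le C'\A_D$. This proves the claim.

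Let $M(T)=\sup_{H\times[T,\infty)}\phi\le2$. The claim and \eqref{eq:mean} give $M(T)\le\frac12M(T)$ for large $T$, so $M(T)=0$. By \eqref{eq:mean} and Gronwall's inequality, $\phi=0$ on $H\times(0,\infty)$. However, $d(s)\to0$ as $s\to0$ by \eqref{eq:growth}, so $\phi(v,s)\to2$. This is a contradiction.
\end{proof}

Next we recall the entropy of a convex body $D\subset\R^k$, $k\ge2$:
\[
\mathcal E(D)=\sup_{z\in\inte D}\mathcal E(D,z),\qquad
\mathcal E(D,z)=\frac1{1-p}\log\int_{\Sp^{k-1}}h_{D-z}^{1-p}\frac{d\sigma}{|\Sp^{k-1}|}-\frac1k\log\frac{|D|}{|B_1^k|}.
\]
For $p=1$ the first term is the mean of $\log h_{D-z}$. The entropy is scale invariant and continuous in $D$. By \cite[Section 2]{AGN}, the supremum is attained at an interior point, and for $\alpha>\frac1{k+1}$ we have $\mathcal E\ge0$ with equality exactly for balls. The next lemma adapts the monotonicity formula of \cite{AGN} to the weak equation.

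\begin{lemma}[entropy]\label{lem:entropy}
Let $D_s\subset\R^k$ be convex bodies which increase from $\{0\}$ to $\R^k$, have support functions concave in $s$, and satisfy \eqref{eq:weak} on $\Sp^{k-1}$ with weight $c\sigma$. If $k\ge2$, then $\mathcal E(D_s)$ is non-decreasing. If it is constant, or if $k=1$, then $D_s=\overline B_{c's^\beta}$ for some $c'>0$.
\end{lemma}

\begin{proof}
Concavity and exhaustion give $F_{s,s'}>0$. So \eqref{eq:weak} yields $\A_{D_s}=cF^{-p}\sigma$ for almost every $s$. Applying \eqref{eq:mink} on both sides of $s$ gives $\frac d{ds}|D_s|=\int F\,d\A_{D_s}$ for almost every $s$. For $z\in\inte D_s$, put $f=F/h_{D_s-z}$ and $\varsigma=h_{D_s-z}\A_{D_s}$. Then
\[
\frac d{ds}\mathcal E(D_s,z)=\frac{\int f^{p+1}d\varsigma}{\int f^pd\varsigma}-\frac{\int f\,d\varsigma}{\int d\varsigma}\ge0,
\]
with equality only if $f$ is constant. Since $\mathcal E(D_s,z)$ is locally Lipschitz in $s$, the monotonicity follows.

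If $\mathcal E(D_s)$ is constant, let $z$ attain the supremum for $D_1$. Then $\mathcal E(D_s,z)$ is constant for $s\ge1$. So for some $s>1$, the measure $\A_{D_s}$ is a multiple of $h_{D_s-z}^{-p}\sigma$. This density is positive and Lipschitz, so $D_s$ is smooth by \cite{Caf} and Schauder theory. A smooth closed shrinker with $\alpha>\frac1{k+1}$ is a sphere \cite{An03,BCD}. Hence $\mathcal E\equiv0$, and every $D_s$ is a ball, as is automatic for $k=1$. If $r(s)$ is its radius, then $F^pr^{k-1}=c$ almost everywhere. Thus the balls are concentric, and $r=c's^\beta$.
\end{proof}

\begin{theorem}\label{thm:limit}
Every $k$-limit has the form
\[
\K_s=\{(x+Ly,y):x\in Q,\ |y|\le cs^\beta\}
\]
for a convex body $Q\subset\R^m$, a linear map $L:\R^k\to\R^m$, and $c>0$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:entire} and the lifting argument in its first step, the recession cone of $\U$ projects onto $\R^k$. It meets $\ker\pi$ only at $0$, so it is the graph of a linear map $L$. By Lemma \ref{lem:fiber}, $\K_s=\{(x+Ly,y):x\in Q,\ y\in D_s\}$ for some $Q$. Thus $\A_s|_{\Sp^{k-1}}=|Q|\A_{D_s}$, and Lemma \ref{lem:entropy} applies to $D_s$. This settles $k=1$.

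For $k\ge2$, the bounded monotone function $\mathcal E(D_s)$ has a limit as $s\to\infty$. The projections of a blow-down have constant entropy equal to this limit. Lemma \ref{lem:entropy} applies to them too, so the limit is $0$. Hence $\mathcal E(D_s)\equiv0$, and we apply the lemma once more.
\end{proof}

\section{Region swept out by an ancient flow}\label{sec:sweep}

\begin{definition}[rank]
Let $a_1(s)\ge\dots\ge a_N(s)$ be the semi-axes of the John ellipsoid of $\K_s$. The \textit{rank} of an ancient flow is the largest $k\ge1$ such that $\liminf_{s\to\infty}a_k(s)/a_1(s)>0$.
\end{definition}

\begin{theorem}\label{thm:sweep}
Suppose that an ancient flow has rank $k$ and that $\alpha>\frac1{k+1}$. If $k=N$, it is a shrinking sphere. If $k<N$, then after a rigid motion it sweeps out $\Omega\times\R^k$, where $\Omega\ni0$ is bounded, and
\begin{equation}\label{eq:asym}
S/P\to1\ \text{ uniformly as }s\to\infty,\qquad P(\xi,\zeta,s):=h_\Omega(\xi)+R(s)|\zeta|.
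\end{equation}
\end{theorem}

\begin{proof}
Put the extinction point at the origin, and write $d(s)=\diam\K_s$ in this proof. If $k=N$, the limits of $\K_{Ts}/d(T)$ as $T\to\infty$ are $N$-limits, hence balls centered at the origin. So the flow exhausts $\R^N$ and its entropy tends to $0$. Lemma \ref{lem:entropy} shows that it is a shrinking sphere. From now on $k<N$.

\textit{Step 1: growth of the axes.} Let $q=a_{k+1}/d$, so that $\liminf_{s\to\infty}q=0$. Let $E_s$ be the span of the $k$ longest axes. Take any $T_j\to\infty$ with $q(T_j)\to0$. Let $A_j$ map the basis of $\R^m$ to the $m$ shortest semi-axes, and map $\R^k$ onto $E_{T_j}$ by a similarity of ratio $d(T_j)$. A subsequence of $A_j^{-1}\K_{T_js}$ converges to a limit flow. Its projections are the limits of $\K_{T_js}/d(T_j)$ up to rotation. They have bounded eccentricity because the rank is $k$, so Theorem \ref{thm:limit} applies.

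The fibers of the limit are translates of one another and have diameter at most $2N$. So for fixed $\Lambda\ge1$ and large $j$, the chords of $\K_{\Lambda T_j}$ orthogonal to $E_{T_j}$ have length at most $4Na_{k+1}(T_j)$. By the min-max principle for the axes of an ellipsoid,
\begin{equation}\label{eq:step}
a_{k+1}(\Lambda T_j)\le2Na_{k+1}(T_j),\qquad\text{while}\qquad d(\Lambda T_j)/d(T_j)\to\Lambda^\beta .
\end{equation}
Moreover, $\K_{T_j}/d(T_j)$ is $o(1)$-close to $E_{T_j}\cap\overline B_{1/2}$.

Fix $\Lambda$ with $\Lambda^\beta>4N$. As the sequence was arbitrary, $q(\Lambda T)\le\frac12q(T)$ whenever $T$ is large and $q(T)$ is small. Iterating, and using \eqref{eq:doubling} for intermediate times, we get $q(s)\to0$. So the above conclusions hold for all $T_j\to\infty$ and all $\Lambda$. It follows that
\[
a_{k+1}(s)=s^{o(1)},\qquad d(s)=s^{\beta+o(1)} .
\]

\textit{Step 2: the axis of the cylinder.} The body $\K_s$ contains $0$, so it lies within distance $2Na_{k+1}(s)$ of $E_s$. It also contains a $k$-disk of radius $a_k(s)$ parallel to $E_s$. Hence the angle between $E_s$ and $E_{s'}$ is at most $s^{-\beta+o(1)}$ for $s\le s'\le2s$. By summation $E_s$ converges at this rate to a subspace, which we rotate to $\R^k$. Then
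\begin{equation}\label{eq:thin}
|x|\le s^{o(1)}\ \text{ on }\K_s,\qquad\K_s/d(s)\to\{0\}\times\overline B{}^k_{1/2}.
\end{equation}
So $\R^k$ lies in the recession cone of the swept region, and this region is $\Omega\times\R^k$ for an open convex set $\Omega$.

\textit{Step 3: $\Omega$ is bounded.} Fix $z\in\Omega\times\{0\}$, and let $Q_s$ be the fiber of $\K_s-z$ over $0$. Let $A=\diag(I_m,T^\beta I_k)$. For large $T$, \eqref{eq:thin} shows that the support function of $A^{-1}(\K_T-z)$ is at least $\max\{c|\xi|,\,T^{-o(1)}|\zeta|-T^{o(1)}|\xi|\}$. Thus
\[
B_r\subset A^{-1}(\K_T-z)\subset A^{-1}(\K_{2T}-z)\subset B_{1/r},\qquad r=T^{-o(1)} .
\]
If $X\in Q_T$ and $X\cdot\eta\ge r/2$, then $|\xi|\ge r^2/2$. Lemma \ref{lem:chord} and \eqref{eq:rhosmall} give $Q_{2T}\subset(1+T^{-\gamma})Q_T$ for some $\gamma>0$ and all large $T$. The product of these factors over dyadic $T$ converges, so $\Omega$ is bounded.

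\textit{Step 4: asymptotics.} Now take $A=\diag(I_m,\frac12d(T)I_k)$. The bodies $A^{-1}\K_T$ have bounded geometry, by the same estimate of the support function. Every limit of $A^{-1}\K_{Ts}$ is a $k$-limit which contains $\overline\Omega\times\{0\}$ and lies in $\overline\Omega\times\R^k$. By Theorem \ref{thm:limit} it equals $\overline\Omega\times\overline B_{s^\beta}$. By \eqref{eq:weak} its weight is $\beta^p|\Omega|\sigma$. Comparing with Lemma \ref{lem:conc} gives $\Theta T^p(d(T)/2)^{1-p-k}\to\beta^p|\Omega|$, that is, $d(T)/2R(T)\to1$. Moving the origin to $z$, we obtain \eqref{eq:asym}.
\end{proof}

\section{Existence and the range of powers}\label{sec:ex}

\subsection{Construction in a cylinder}

\begin{theorem}[existence in Theorem \ref{thm:cyl} (2)]\label{thm:exist}
If $\alpha>\frac1{k+1}$, some $O(k)$-symmetric ancient flow sweeps out $\Omega\times\R^k$.
\end{theorem}

\begin{proof}
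Let $\K^j_s$, $0<s\le T_j$, be the flow starting from $\overline\Omega\times\overline B_j$. It is $O(k)$-symmetric. Let $l(s)$ be the radius of $\pi\K_s^j$, let $Q_s$ be the fiber over $0$, and let $s_j>0$ be the least $s$ with $Q_s\supset\frac12\Omega$. The constants below do not depend on $j$.

For $s\ge s_j$, the support function lies between $\max\{c|\xi|,\,l|\zeta|-C|\xi|\}$ and $C|\xi|+l|\zeta|$. So it is comparable to $|\xi|+l|\zeta|$. Since $|\zeta|^{1-p}$ is integrable, Lemma \ref{lem:life} gives $s^p\asymp l^{k+p-1}$ when $l\ge1$. When $l\le1$, comparison with a sphere gives $s\le C$. Hence $T_j\to\infty$, and there is $s_0$ such that $l(s)\asymp s^\beta$ for $s\ge\max\{s_0,s_j\}$.

For such $s$, rescale by $\diag(I_m,l(s)I_k)$ and $T=s$. Lemma \ref{lem:chord} and \eqref{eq:rhosmall} show that $Q_{s'}\subset(1+Cs^{-\gamma})Q_s$, where $s'=\min\{2s,T_j\}$ and $\gamma=\kappa/(N+p)$, provided $s_0$ is large. Iterating up to $T_j$, we get
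\begin{equation}\label{eq:fill}
\overline\Omega\subset(1+Cs^{-\gamma})Q_s .
\end{equation}
Enlarge $s_0$ so that $Cs_0^{-\gamma}\le\frac13$. If $s_j\ge s_0$, then $\frac12\overline\Omega\times\{0\}$ lies in the interior of $\K^j_{s_j}$, contradicting the minimality of $s_j$. So \eqref{eq:fill} and $l\asymp s^\beta$ hold on $[s_0,T_j]$. By the Blaschke selection theorem and Proposition \ref{prop:wp}, a subsequence converges to an ancient flow with the same bounds. It sweeps out $\Omega\times\R^k$.
\end{proof}

\subsection{Obstruction and entire ovals for small powers}

\begin{theorem}[Theorem \ref{thm:cyl} (1)]\label{thm:none}
If $\alpha\le\frac1{k+1}$, no ancient flow lies in $\overline\Omega\times\R^k$.
\end{theorem}

\begin{proof}
Suppose that there is one, and put its extinction point at the origin. For $T\ge2$ let $A=\diag(I_m,A')$, where $A'$ is positive symmetric and $A'\overline B_1$ is a translate of the John ellipsoid of $\pi\K_T$. By \eqref{eq:doubling}, $c\le A'\le CT$. The volume of a convex body is at least $c(N)$ times the product of the volumes of its projection and of any fiber. Hence $A^{-1}\K_T$ has bounded geometry, and the weight of $A^{-1}\K_{Ts}$ has mass at least $c$.

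Since $p-N-1\ge-m$ and $|A^{-1}\eta|\le C$, we have
\[
\int_{\Sp^n}|A^{-1}\eta|^{p-N-1}d\eta\le C\int_{\Sp^n}(|\xi|+T^{-1}|\zeta|)^{-m}d\eta\le C\log T .
\]
So \eqref{eq:rho} gives $\rho\ge c/\log T$ on $\{|\zeta|\le|\xi|\}$. Put $u_T(\xi)=S(\xi,0,T)-S(\xi,0,T/2)\le C$. The rescaled flow satisfies $F_{1/2,1}\le2u_T(\xi)+C|\zeta|$, and $\int F_{1/2,1}^{-p}d\mu\le C$ by \eqref{eq:weak}. As $p-k\ge1$, we obtain
\[
c\int_{\Sp^{m-1}}\frac{d\xi}{u_T}\le\int_{\Sp^{m-1}}\int_{|\zeta|\le1}(u_T(\xi)+|\zeta|)^{-p}\,d\zeta\,d\xi\le C\log T .
\]
By the Cauchy-Schwarz inequality, $\int_{\Sp^{m-1}}u_T\ge c/\log T$. Summing over $T=2^i$ shows that $\int_{\Sp^{m-1}}S(\xi,0,T)\,d\xi$ is unbounded. This contradicts the boundedness of $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oval}]
We follow the construction of ovals for the mean curvature flow in \cite{White,HH}. Start the flow from the ellipsoid with semi-axes $(1,\dots,1,j)$, $j>2$, and put $h=S(e_1,\cdot)$ and $l=S(e_N,\cdot)$. The flow converges to a round point \cite{An98,An03,AGN,BCD}, so $l/h\to1$ at extinction. Rescale parabolically so that $s=1$ is the largest $s$ with $l=2h$.

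By symmetry and Lemma \ref{lem:life}, the slices at $s=1$ have bounded geometry. At the initial time $T_j$ we have $h\ge c$, so the same lemma and $p\ge1$ give $T_j^p\ge cj$. The last assertion of Lemma \ref{lem:weak} gives $S(\cdot,s)\le2sS(\cdot,1)$ for $1\le s\le T_j/2$. Hence a subsequence converges to an $O(n)\times\mathbb Z_2$-symmetric ancient flow with $l\ge2h$ for all $s\ge1$. It is not a sphere. Theorem \ref{thm:none} with $k=1$ shows that $h\to\infty$, so it sweeps out $\R^N$.
\end{proof}

\section{Uniqueness in a cylinder}\label{sec:uni}

We fix $1\le k\le n$, $\alpha>\frac1{k+1}$ and $\Omega\ni0$, and let $P$ be as in \eqref{eq:asym}. We consider numbers $T_j\to\infty$ and $\e_j\in(0,1]$, and space-time translates $S_j,S_j'$ of ancient flows, such that
\begin{enumerate}
\item[(a)] $S_j/P\to1$ and $S_j'/P\to1$ as $j\to\infty$, uniformly for $s\ge T_j/2$;
\item[(b)] $|S_j'-S_j|\le\e_jP$ for $s\ge T_j$;
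\item[(c)] for each $j$, $|S_j'-S_j|/P\to0$ uniformly as $s\to\infty$.
\end{enumerate}
We will find the limit of $(S_j'-S_j)/\e_j$. In this section $o(1)$ refers to $j\to\infty$.

\subsection{Estimate on the sides}

\begin{lemma}\label{lem:side}
For $s\ge T_j$ we have $|S_j'-S_j|\le C\e_j\big(R(s)|\zeta|+o(1)P\big)$.
\end{lemma}

\begin{proof}
Fix a large $j$ and $0<\e'\ll\e_j$. By (c), $|S_j'-S_j|<\e'S_j$ at every sufficiently large time $s_1$. Let $S,S'$ be smooth flows which approximate $S_j,S_j'$ closely on $[T_j/2,s_2]$, where $s_2\gg s_1$. As in \eqref{eq:speed}, we compare $F$ with the difference quotients between $s$ and $(1\pm\tau)s$. Letting $\tau\to0$ slowly with $j$, we obtain from (a)
\begin{equation}\label{eq:sF}
\big|sF-\beta R|\zeta|\big|\le o(1)P\qquad\text{for }T_j\le s\le s_1 .
\end{equation}
Let $H=(|\xi|^2+R^2|\zeta|^2)^{1/2}$, so that $\partial_sH\ge0$ and $\det W[H]=R^{2k}H^{-N-1}$. Fix $\Lambda$ with $\Lambda S\ge2H$, fix $0<\gamma<\kappa/(n+p)$, and put
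\[
\Phi=sF+s^{-\gamma}(\Lambda S-H).
\]
On the region $U=\{R(s)|\zeta|<|\xi|\}$ we have $H\asymp1$, so \eqref{eq:L} gives
\[
s\LL\Phi\ge-C\,sF+cs^{-\gamma}+cs^{\frac\kappa n-\gamma}(sF)^{1+\frac pn}.
\]
If $(C+1)sF\le cs^{-\gamma}$, the right side is at least $sF$. Otherwise the last term is at least $c's^{(\kappa-(n+p)\gamma)/n}sF$, which exceeds $(C+1)sF$ for large $s$. Hence $\LL\Phi\ge F$ in $U$. Outside $U$ we have $\Phi\ge sF\ge cP$ by \eqref{eq:sF}.

Therefore $C\e_j\Phi+\e'S$ is a supersolution in $U$. It dominates $S'-S$ outside $U$ and at $s=s_1$, hence everywhere by \eqref{eq:sub}. By \eqref{eq:sF}, $\Phi\le\beta R|\zeta|+o(1)P$. We remove the approximation, let $s_1\to\infty$ and $\e'\to0$, and then exchange the two flows.
\end{proof}

\subsection{Linearization at the collapsed limit}

We rescale both flows by $\diag(I_m,R(T_j)I_k)$ and $T_j$. Then we replace them by smooth solutions on $[\frac12,j]$ which are $\e_j/j$-close to them, and keep the notation $S_j,S_j'$. By (a), Lemma \ref{lem:conc} and \eqref{eq:speed}, locally uniformly for $s\ge1$,
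\begin{equation}\label{eq:conv}
S_j,S_j'\to h_\Omega(\xi)+s^\beta|\zeta|,\qquad F_j,F_j'\to F_\infty:=\beta s^{\beta-1}|\zeta|,\qquad\mu_j\to\beta^p|\Omega|\sigma .
\end{equation}
Let $\LL_j,\LL_j'$ be the linearizations at $S_j,S_j'$, and let $\delta_j=(S_j'-S_j)/\e_j$. By \eqref{eq:sub} and Lemma \ref{lem:side},
\begin{equation}\label{eq:delta}
\LL_j\delta_j\le0\le\LL_j'\delta_j,\qquad|\delta_j|\le Cs^\beta|\zeta|+o(1).
\end{equation}
The linearization of the $\alpha$-GCF at a shrinking sphere in $\R^k$ is
\begin{equation}\label{eq:heat}
\partial_s\phi+\frac{\alpha\beta}s\big(\Delta_{\Sp^{k-1}}\phi+(k-1)\phi\big)=0 .
\end{equation}
We extend functions on $\Sp^{k-1}$ to $\Sp^n$ as $|\zeta|\phi(\zeta/|\zeta|)$.

\begin{lemma}[comparison with the limit equation]\label{lem:test}
Let $\phi$ be a smooth solution to \eqref{eq:heat} on $[1,s_1]$, and let $s_j\in[1,s_1]$. If $\delta_j\le\phi+o(1)$ at time $s_j$, then $\delta_j\le\phi+o(1)$ on $\Sp^n\times[1,s_j]$. The same holds for lower bounds.
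\end{lemma}

\begin{proof}
For small $\e>0$, the function $h=h_\Omega(\xi)+s^\beta|\zeta|-\e\phi$ is the support function of a product $\overline\Omega\times D^\e_s$. The restriction of its area measure to $\Sp^{k-1}$ is $|\Omega|s^{\beta(k-1)}J\sigma$, where
\[
J=1-\e s^{-\beta}(\Delta\phi+(k-1)\phi)+O(\e^2).
\]
Let $g=\chi F_\infty^{-p}J(\zeta/|\zeta|,s)$, where $\chi\ge0$ is a smooth cutoff on $\Sp^n$ which vanishes near $\{\zeta=0\}$ and equals $1$ for $|\zeta|\ge\e^2$. By \eqref{eq:conv}, $g\mu_j$ converges to the above restriction.

Partition $[1,s_1]$ with mesh at most $\e^2$. At each node, add to $g\rho_j$ smooth positive densities converging weakly to the rest of the area measure. The first moment $b_j$ of the sum tends to zero, and we cancel it by adding $\frac N{|\Sp^n|}(|b_j|-b_j\cdot\eta)\ge0$. The Minkowski problem for a smooth positive density with zero first moment has a smooth solution \cite{CY}. Up to translation, solutions depend continuously on the measure \cite[Chapter 8]{Sch}. We thus obtain at each node smooth support functions $h_j\to h$ with $\det W[h_j]\ge g\rho_j$.

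Interpolate linearly in $s$. Since $\det^{1/n}$ is concave, we get
\[
h_j=h+O(\e^2)+o(1),\quad\partial_sh_j=\partial_sh+O(\e^2)+o(1),\quad\det W[h_j]\ge(1-C\e^2)g\rho_j .
\]
For $|\zeta|\ge\e^2$, \eqref{eq:L} and \eqref{eq:heat} now give
\[
\LL_j(S_j-h_j)\ge-(1+n\alpha)F_\infty+(F_\infty-\e\partial_s\phi)+n\alpha F_\infty J^{\frac1n}-C\e^2-o(1)\ge-C\e^2-o(1).
\]
For $|\zeta|\le\e^2$ the same bound holds, because $F_\infty$ and $\partial_sh$ are $O(\e^2)$. Fix $\Lambda$, independent of $\e$ and $j$, with $\LL_j(e^{\Lambda(s_1-s)}S_j)\ge1$. For large $j$,
\[
\e^{-1}(S_j-h_j)+C\e\,e^{\Lambda(s_1-s)}S_j
\]
is a supersolution which dominates $\delta_j$ at time $s_j$. It equals $\phi+O(\e)+o(1)$. We apply the maximum principle and let $\e\to0$. For lower bounds we use $-\delta_j$ and $\LL_j'$.
\end{proof}

We have no modulus of continuity for $\delta_j$. The following lemma takes its place.

\begin{lemma}[two-sided envelopes]\label{lem:wulff}
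Fix $s_0\ge1$ and a small $\lambda>0$. Along a subsequence, there are times $s_j\to s_*$ in $I=[s_0+1,s_0+2]$ and continuous functions $g'\le g$ on $\Sp^{k-1}$ such that
\[
g'-o(1)\le\delta_j(\cdot,s_j)\le g+o(1)\ \text{ on }\Sp^n,\qquad\int_{\Sp^{k-1}}(g-g')\,d\sigma\le C\lambda .
\]
The constant $C$ does not depend on $\lambda$.
\end{lemma}

\begin{proof}
We first suppress the index $j$. For $s\in I$, let $\psi=S-\lambda\delta>0$, and consider the Wulff shape
\[
\Gamma_s=\{X:X\cdot\eta\le\psi(\eta,s)\text{ for all }\eta\in\Sp^n\}.
\]
It lies between $(1\pm C\lambda)\K_s$. Its area measure is concentrated on the contact set $\mathcal C=\{h_{\Gamma_s}=\psi\}$; see \cite[Section 7.5]{Sch}. For $\eta\in\mathcal C$ we have $W[\psi]\ge0$, and the only point of $\Gamma_s$ with normal $\eta$ is $\psi\eta+\bar\nabla\psi$. By the area formula, $\A_{\Gamma_s}=Y^n\A_s$, where $Y=0$ off $\mathcal C$, and $0\le Y\le(\det W[\psi]/\det W[S])^{1/n}$ on $\mathcal C$.

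Since $\LL\psi\ge-(1+n\alpha)F$, \eqref{eq:L} gives $\partial_s\psi\le F(1+n\alpha-n\alpha Y)$ on $\mathcal C$. The volume $|\Gamma_s|$ is Lipschitz in $s$. By \eqref{eq:mink} and $h_{\Gamma_{s'}}\le\psi(\cdot,s')$, for almost every $s$ we have
\begin{align*}
\frac d{ds}|\Gamma_s|\le\int\partial_s\psi\,d\A_{\Gamma_s}
&\le\int\big((1+n\alpha)Y^n-n\alpha Y^{n+1}\big)F\,d\A_s\\
&=\frac d{ds}|\K_s|+(1-\alpha)\int F\,(d\A_{\Gamma_s}-d\A_s)-\alpha\int\Psi(Y)F\,d\A_s,
\end{align*}
where $\Psi(Y)=nY^{n+1}-(n+1)Y^n+1\ge0$. Since $F_\infty$ is a support function, $\int F_\infty d\A_L$ is a multiple of a mixed volume, so it is monotone and homogeneous in $L$. Hence the middle term is $O(\lambda)+o(1)$. Integrating over $I$, we obtain $\int_I\int\Psi(Y)F\,d\A_s\,ds\le C\lambda$ for large $j$.

The same argument applies to the Wulff shape $\Gamma_s'$ of $S'+\lambda\delta$, with contact set $\mathcal C'$. So there is $s_j\in I$ at which
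\begin{equation}\label{eq:Psi}
\int\Psi(Y)F\,d\A_{s_j}+\int\Psi(Y')F'\,d\A'_{s_j}\le C\lambda .
\end{equation}
Let $\Gamma_j,\Gamma_j'$ be the Wulff shapes at this time. Along a subsequence $s_j\to s_*$, $\Gamma_j\to\Gamma$ and $\Gamma_j'\to\Gamma'$.

Let $G$ be a compact subset of $\{\xi\ne0,\ \zeta\ne0\}$. On $G$ the speeds are bounded below, so $\A_{s_j}(G)\le C_G\mu_j(G)\to0$. Also $\int_GY^{n+1}d\A_{s_j}$ is bounded by \eqref{eq:Psi}. H\"older's inequality gives $\A_{\Gamma_j}(G)\to0$. So $\A_\Gamma$ is concentrated on $\{\xi=0\}\cup\{\zeta=0\}$. The product of the projections of $\Gamma$ to $\R^m$ and $\R^k$ contains $\Gamma$ and has the same support function on this set. By \eqref{eq:mink} it equals $\Gamma$.

By \eqref{eq:delta}, $\Gamma$ lies between the bodies $\overline\Omega\times\overline B_{s_*^\beta\pm C\lambda}$, so its first factor is $\overline\Omega$. The same holds for $\Gamma'$. At time $s_j$ we have
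\[
\lambda^{-1}(h_{\Gamma_j'}-S_j')\le\delta_j\le\lambda^{-1}(S_j-h_{\Gamma_j}),
\]
with equalities on $\mathcal C\cap\mathcal C'$. The outer terms converge uniformly to functions $g'\le g$ of $\zeta$ alone, which are homogeneous of degree one and bounded by $C|\zeta|$.

Finally, a compact subset of $\{g>g',\ |\zeta|>\frac12\}$ is disjoint from $\mathcal C\cap\mathcal C'$ for large $j$. On it, both $F\A_{s_j}$ and $F'\A_{s_j}'$ are comparable to $\mu_j$. Since $\Psi(0)=1$, \eqref{eq:Psi} shows that its $\mu_j$-measure is at most $C\lambda$. Hence $\sigma(\{g>g'\})\le C\lambda$, which gives the integral bound.
\end{proof}

\begin{proposition}\label{prop:linear}
A subsequence of $\delta_j$ converges, locally uniformly on $\Sp^n\times[1,\infty)$, to $a\,s^{\beta-1}|\zeta|+b\cdot\zeta$ for some $a\in\R$ and $b\in\R^k$.
\end{proposition}

\begin{proof}
Given $s_0$ and $\lambda$, apply Lemma \ref{lem:wulff}. Choose solutions $\phi,\phi'$ to \eqref{eq:heat} which are finite sums of spherical harmonics, with $g\le\phi\le g+\lambda$ and $g'-\lambda\le\phi'\le g'$ at time $s_*$. By Lemma \ref{lem:test},
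\[
\phi'-o(1)\le\delta_j\le\phi+o(1)\quad\text{on }\Sp^n\times[1,s_0].
\]
The $L^1$ to $L^\infty$ estimate for the heat equation gives $\phi-\phi'\le C(s_0)\lambda$ there. Let $\lambda\to0$ and $s_0\to\infty$. A diagonal subsequence of $\delta_j$ converges locally uniformly to a solution $\delta_\infty$ of \eqref{eq:heat}.

By (b), $|\delta_\infty|\le s^\beta$ on $\Sp^{k-1}$. The component of $\delta_\infty$ of degree $\ell$ is proportional to $s^{\alpha\beta(\ell-1)(\ell+k-1)}$. For $\ell\ge2$ the exponent is at least $\alpha\beta(k+1)>\beta$, so this component vanishes. For $\ell=0$ and $\ell=1$ the exponents are $\beta-1$ and $0$.
\end{proof}

\subsection{Proof of the classification}

\begin{theorem}\label{thm:unique}
Two ancient flows satisfying \eqref{eq:asym} with the same $\Omega$ and $k$ differ by a translation in time and along $\R^k$.
\end{theorem}

\begin{proof}
Let $S,S'$ be their support functions. For large $T$, \eqref{eq:asym} and the intermediate value theorem give $\tau_T=o(T)$ and $y_T=o(R(T))$ with the following property. If $S^T(\eta,s)=S'(\eta,s+\tau_T)+y_T\cdot\zeta$, then $(S^T-S)(\cdot,T)$ is orthogonal in $L^2(\Sp^{k-1})$ to constants and to linear functions. Put
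\[
\e_T=\sup_{\Sp^n\times[T,\infty)}|S^T-S|/P .
\]
Then $\e_T\to0$. If $\e_T=0$ for some $T$, we are done by Proposition \ref{prop:wp}. Otherwise the supremum is attained at some time $s_T\ge T$, since the quotient tends to zero as $s\to\infty$.

Let $T'=\max\{T,s_T/2\}$. Along a sequence $T\to\infty$, the data $(T',\e_T,S,S^T)$ satisfy (a), (b), (c), and $s_T/T'\to\bar s\in[1,2]$. The limit in Proposition \ref{prop:linear} satisfies
\[
\max_{\Sp^n}\frac{\big|a\,s^{\beta-1}|\zeta|+b\cdot\zeta\big|}{h_\Omega(\xi)+s^\beta|\zeta|}=|a|s^{-1}+|b|s^{-\beta}\le1\qquad(s\ge1),
\]
with equality at $\bar s$. So $(a,b)\ne0$, this function of $s$ is strictly decreasing, and $\bar s=1$. Thus $T'=T$ eventually. The orthogonality then gives $a=0$ and $b=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cyl} (2)]
If $\alpha>\frac12$, then $\alpha>\frac1{k+1}$ for every $k\ge1$. So Theorem \ref{thm:sweep} applies to every ancient flow, and Theorem \ref{thm:main} follows from Theorems \ref{thm:exist} and \ref{thm:unique}.

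In Theorem \ref{thm:cyl} (2), a flow which sweeps out $\Omega\times\R^k$ with projections of bounded eccentricity has rank $k$. The $O(k)$-symmetric flow of Theorem \ref{thm:exist} is one of these. The same three theorems give the conclusion.
\end{proof}

\section{Ancient flows with flat sides}\label{sec:flat}

\begin{proof}[Proof of Theorem \ref{thm:cyl} (3)]
Suppose that $b:=k-p>0$. We may assume $B=B_r(0)\subset\Omega$. On $0\le v\le u$, let
\[
f(u,v)=ru+\theta v+\e v^{1+b}u^{-b},
\]
where $\e>0$ is so small that $\theta+\e<1$ and $f_u\ge r/2$. Put $h=f(|\xi|,R(s)|\zeta|)$ on $U=\{R(s)|\zeta|\le|\xi|\}$.

To compute at a given time $T$, rescale by $\diag(I_m,R(T)I_k)$ and $T$, and write $u=|\xi|$ and $v=|\zeta|>0$. The eigenvalues of $W[h]$ are $f_u/u\ge c$ with multiplicity $m-1$, $f_v/v\ge\theta/v$ with multiplicity $k-1$, and $f_{uu}+f_{vv}\ge cv^{b-1}$. Also $\partial_sh=\beta vf_v\ge cv$. Hence
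\[
(\partial_sh)^p\det W[h]\ge c\,v^{p-k+b}=c,
\]
whereas $\rho\le CT^{-\kappa}$ on $U$ by \eqref{eq:rhosmall}. So there is $s_0$ such that, in the original coordinates,
\begin{equation}\label{eq:barrier}
(\partial_s(\lambda h))^p\det W[\lambda h]>1\quad\text{on }U\cap\{\zeta\ne0,\ s\ge s_0\},\qquad\text{for all }\lambda\in[\tfrac12,1).
\end{equation}

By \eqref{eq:asym}, after enlarging $s_0$ we have $h<S$ on $\{R|\zeta|=|\xi|,\ s\ge s_0\}$. For each $\lambda<1$, we also have $\lambda h<S$ on $U$ at every sufficiently large time $s_1$. These strict inequalities persist for a close smooth approximation $\tilde S$ on $[s_0,s_1]$.

Suppose that $\tilde S-\lambda h$ vanishes somewhere in $U$, and take the largest such time. The zero is not on $\{\zeta=0\}$, where the conical term $\theta R|\zeta|$ prevents a smooth function from touching $\lambda h$ from above. At any other zero, $\partial_s\tilde S\ge\lambda\partial_sh$ and $W[\tilde S]\ge\lambda W[h]$, contradicting \eqref{eq:barrier}. Removing the approximation, and letting $s_1\to\infty$ and $\lambda\to1$, we get $S\ge r|\xi|+\theta R|\zeta|$ on $U$ for $s\ge s_0$. Outside $U$ this holds for large $s$ by \eqref{eq:asym}. Hence $\overline B_r\times\overline B_{\theta R(s)}\subset\K_s$.

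It remains to consider a ball $\Omega$ with $p\ge k$. By uniqueness, the flow is invariant under the rotations of $\Omega$. If $\K_s$ touches the cylinder, then $S(\xi,0,s')=h_\Omega(\xi)$ for all $\xi$ and all $s'\ge s$. So $F_{s,2s}\le C|\zeta|$, and \eqref{eq:weak} gives
\[
|\partial\K_{2s}|\ge c\int_{\Sp^n}|\zeta|^{-p}d\eta=\infty,
\]
which is impossible.
\end{proof}

\begin{thebibliography}{BCNSWW22}

\bibitem[And94]{An94} B. Andrews, \emph{Harnack inequalities for evolving hypersurfaces}, Math. Z. 217 (1994).

\bibitem[And98]{An98} B. Andrews, \emph{Evolving convex curves}, Calc. Var. Partial Differential Equations 7 (1998).

\bibitem[And99]{An99} B. Andrews, \emph{Gauss curvature flow: the fate of the rolling stones}, Invent. Math. 138 (1999).

\bibitem[And00]{An00} B. Andrews, \emph{Motion of hypersurfaces by Gauss curvature}, Pacific J. Math. 195 (2000).

\bibitem[And03]{An03} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. 16 (2003).

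\bibitem[AGN16]{AGN} B. Andrews, P. Guan, L. Ni, \emph{Flow by powers of the Gauss curvature}, Adv. Math. 299 (2016).

\bibitem[BCNSWW22]{BCNSWW} T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei, V.-M. Wheeler, \emph{Ancient solutions for flow by powers of the curvature in $\R^2$}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem[BLT20]{BLT20} T. Bourni, M. Langford, G. Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem[BLT21]{BLT21} T. Bourni, M. Langford, G. Tinaglia, \emph{Collapsing ancient solutions of mean curvature flow}, J. Differential Geom. 119 (2021).

\bibitem[BCD17]{BCD} S. Brendle, K. Choi, P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017).

\bibitem[Caf90]{Caf} L. Caffarelli, \emph{A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity}, and \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. 131 (1990).

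\bibitem[Che15]{Chen} S. Chen, \emph{Convex solutions to the power-of-mean curvature flow}, Pacific J. Math. 276 (2015).

\bibitem[CY76]{CY} S.-Y. Cheng, S.-T. Yau, \emph{On the regularity of the solution of the $n$-dimensional Minkowski problem}, Comm. Pure Appl. Math. 29 (1976).

\bibitem[CCD24]{CCD} B. Choi, K. Choi, P. Daskalopoulos, \emph{Uniqueness of ancient solutions to Gauss curvature flow asymptotic to a cylinder}, J. Differential Geom. 127 (2024).

\bibitem[CCN25]{CCN} B. Choi, K. Choi, D. Noh, \emph{Ancient Gauss curvature flows of bounded width}, arXiv:2510.05614.

\bibitem[Cho91]{Chow} B. Chow, \emph{On Harnack's inequality and entropy for the Gaussian curvature flow}, Comm. Pure Appl. Math. 44 (1991).

\bibitem[DHS10]{DHS} P. Daskalopoulos, R. Hamilton, N. Sesum, \emph{Classification of compact ancient solutions to the curve shortening flow}, J. Differential Geom. 84 (2010).

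\bibitem[Fir74]{Firey} W. Firey, \emph{Shapes of worn stones}, Mathematika 21 (1974).

\bibitem[GN17]{GN} P. Guan, L. Ni, \emph{Entropy and a convergence theorem for Gauss curvature flow in high dimension}, J. Eur. Math. Soc. 19 (2017).

\bibitem[Ham94]{Ham} R. Hamilton, \emph{Worn stones with flat sides}, Discourses Math. Appl. 3 (1994).

\bibitem[HH16]{HH} R. Haslhofer, O. Hershkovits, \emph{Ancient solutions of the mean curvature flow}, Comm. Anal. Geom. 24 (2016).

\bibitem[Sch14]{Sch} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem[SZ26]{SZ} W. Sheng, Y. Zhu, \emph{Past swept domains and interior noncollapsing of convex ancient flows with an elliptic homogeneous speed}, arXiv:2612.05324.

\bibitem[Tso85]{Tso} K. Tso, \emph{On an Aleksandrov-Bakel'man type maximum principle for second-order parabolic equations}, Comm. Partial Differential Equations 10 (1985).

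\bibitem[Urb98]{Urbas} J. Urbas, \emph{Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers}, Math. Ann. 311 (1998).

\bibitem[Wan11]{Wang} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011).

\bibitem[Whi03]{White} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).

\end{thebibliography}

\end{document}
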